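\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\rP{\mathrm{P}}
\def\rE{\mathrm{E}}
\def\fP{\mathfrak{P}}
\def\fe{\mathfrak{e}}
\def\fp{\mathfrak{p}}
\def\ft{\mathfrak{t}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\cR{\mathcal{R}}
\def\eps{\varepsilon}
\def\breps{\bar\varepsilon}
\def\one{\mathbf{1}}
\def\Var{\operatorname{Var}}
\def\osc{\operatorname{osc}}

\begin{document}
\title[Recurrent diffusive random walks in the plane]
{Random walks in weakly disordered planar environments are recurrent and diffusive.}
\author{Claude}
\date{Autonomous unpublished manuscript}
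\keywords{RWRE, critical dimension, CLT, recurrence, Green function, renormalization}
\subjclass[2020]{Primary: 60K37; Secondary: 60F17, 82B28}

\begin{abstract}
We study nearest neighbor random walks on $\Z^2$ in i.i.d.\ uniformly elliptic environments whose law is invariant under the rotation by $\pi/2$. We prove that if the disorder is weak then, in almost every environment, the walk satisfies the functional Central Limit Theorem with the usual normalization and is recurrent. The environment is not assumed to be reversible, balanced or doubly stochastic. The first result extends the theorem of Bricmont and Kupiainen to the critical dimension.
\end{abstract}
\maketitle

\section{Introduction.}
In dimension one an arbitrarily weak disorder changes the behavior of a random walk completely. Sinai \cite{S} proved that a recurrent random walk in a nondegenerate i.i.d.\ random environment (RWRE) travels a distance of order $\ln^2 n$ in $n$ steps. Bolthausen and Goldsheid \cite{BG} showed that the same happens on a strip, unless the potential of the walk is bounded. For walks in a bounded potential, Dolgopyat and Goldsheid \cite{DG} derive the Central Limit Theorem (CLT), the Local Limit Theorem and mixing of the environment from an asymptotic formula for the Green function. Their formula involves a bounded invariant density and a martingale of linear growth. Both are built from products of matrices, so the finite width of the strip is essential.

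In dimension $d\ge3$ the picture is the opposite one. Bricmont and Kupiainen \cite{BK} proved the CLT for small isotropic perturbations of the simple random walk. Sznitman and Zeitouni \cite{SZ} proved the CLT and transience for diffusions, and exit distributions were studied in \cite{BZ, BB}; see also \cite{Bo}. All these proofs use the fact that the effective disorder at scale $L$ decays as a power of $L$.

The plane is the critical case, in which the effective disorder does not change to first order. Derrida and Luck \cite{DL} and Fisher \cite{F} found by formal expansions that it should decay as $1/\ln L$ and that the walk should be diffusive. To our knowledge this has not been proved. Questions on the recurrence of multidimensional RWRE go back to Kalikow \cite{Ka}, and we know of no earlier proof of recurrence for general weakly disordered planar walks. The planar environments for which such results are available carry a martingale or an invariant measure from the outset, as balanced, reversible and doubly stochastic environments do (see \cite{La, KT, Z}). This is also true of the critical incompressible model of \cite{ABK}.

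In this paper we prove that, for a rotation invariant planar environment with weak disorder,
\begin{itemize}
\item the quenched functional CLT holds with normalization $\sqrt n$;
\item the walk is almost surely recurrent.
\end{itemize}

The division into small and large fields comes from \cite{BK}, and the coefficient in the flow of the disorder is the one predicted in \cite{DL, F}. Our reference kernels are in the spirit of finite range decompositions \cite{BGM}. The following ingredients appear to be new. First, we renormalize the generator by multiplying it on the left by local \emph{signed} kernels. In the small field region one step is then a polynomial map which preserves finite range of dependence exactly, so its expansion can be computed with a rigorous error bound. Second, the maximum principle shows that a single defect, however strong, has a small effect on the next scale. As a result all large fields are controlled by one $L^p$ norm. Third, we represent the increments of the Green function as a product of weakly dependent factors. The deterministic part of this product lies exactly on the border between recurrence and transience, and recurrence is decided by its fluctuations.

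The paper is organized as follows. Section \ref{ScModel} introduces the model and the notation, and Section \ref{ScResults} states the results. The renormalization is carried out in Section \ref{ScRG}. In Section \ref{ScExit} it is used to estimate exit probabilities. The CLT is proved in Section \ref{ScCLT} and recurrence in Section \ref{ScGreen}. Two auxiliary lemmas are proved in the Appendix.

\section{Definition of the model and some preparatory results.}\label{ScModel}
\subsection{The model.}
Let $\omega(x,\cdot)$, $x\in\Z^2$, be i.i.d.\ probability vectors indexed by the four unit vectors $v$. Their law and its expectation are denoted by $\rP$ and $\rE$, and $\|\cdot\|_q$ is the norm of $L^q(\rP)$. For a fixed $\omega$ the walk $\xi(n)$ is the Markov chain with kernel $\fP(x,x+v)=\omega(x,v)$. We write $\mathbb P_{\omega,x}$, $\mathbb E_{\omega,x}$ when it starts at $x$. We suppose that
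\begin{gather}
\text{the law of $\omega(0,\cdot)$ is invariant under the rotation by $\pi/2$,}\label{Iso}\\
\omega(0,v)\ge\breps>0\ \text{ for all }v,\qquad \rE\sum_v|\omega(0,v)-\tfrac14|\le\eps.\label{Small}
\end{gather}

\subsection{Conventions and notation.}
Put $R=150$ and $p=10^4$. We choose, in this order, large constants $A$ and $A_*$ and small constants $\kappa$, $\eta_0$ and $\eps$. Only the last two depend on $\breps$. Constants $C,c$ never depend on $\eta_0$, $\eps$ or $k$. In Section \ref{ScRG} they do not depend on $A,A_*,\kappa$ either. Define $L_0=\eta_0^{-100}$ and
\begin{equation}\label{Scales}
M_k=\eta_k^{-\kappa},\quad L_{k+1}=M_kL_k,\quad
\eta_{k+1}^{-2}=\eta_k^{-2}+\frac{\ln M_k}{4\pi}-A_*,\quad \lambda_k=\ln\eta_k^{-2}.
\end{equation}
Then $\eta_{k+1}/\eta_k$ is close to $1$, $L_k\ge\eta_k^{-100}$, and $\eta_k^{-2}\asymp k\ln k$ as $k\to\infty$. For each $\alpha>0$ the sum $\sum_k\eta_k^{2+\alpha}$ tends to zero with $\eta_0$. Since
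$\lambda_{j+1}-\lambda_j=\eta_j^2\ln M_j/(4\pi)+O(\eta_j^2)$ and $\ln M_j=\kappa\lambda_j/2$, we have
\begin{equation}\label{Sums}
\sum_{j<k}\eta_j^2\le C\ln\lambda_k,\quad
\sum_{j<k}\eta_j^2\sqrt{\ln M_j}\le C\sqrt{\lambda_k},\quad
\sum_{j<k}\eta_j^2\frac{\ln M_j}{4\pi}\le\lambda_k+C\ln\lambda_k.
\end{equation}

When we work \emph{at level $k$} we drop the index $k$, mark the objects of level $k+1$ by a prime, and measure distances in units of $L=L_k$. Thus the lattice becomes $L^{-1}\Z^2$, and $\int dx$ means $L^{-2}\sum_x$. The disc of radius $s$ about $x$ is $B(x,s)$. A kernel $K$ is written through its density $K(x,y)$ with respect to $dy$, and $|K|(x)=\int|K(x,y)|dy$. The quantity $|K|$ does not depend on the level, while densities are multiplied by $M^2$ when we pass to the next level. The identity is $I$. A function of one variable also denotes the operator of convolution with it.

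Exponents in expressions $M^C$ are absolute constants. We take $\kappa$ so small that all such expressions are less than $\eta^{-1/100}$. A random quantity is $O^*(\eta^j)$ if its $L^{100}(\rP)$ norm is at most $M^C\eta^j$.

A random kernel $K$ is \emph{local} if it is covariant under translations and the rotation by $\pi/2$, and if its row $K(x,\cdot)$ is supported in $B(x,R)$ and depends only on the environment there. By \eqref{Iso}, $\rE K$ is then an even convolution kernel whose matrix of second moments is scalar.

\subsection{Reference kernels.}
Fix a smooth radial probability density $\varphi$ supported in $B(0,4)$, with $\int x_1^2\varphi=2$. At level $k$ let $\mu$ be the restriction of $\varphi$ to the lattice, normalized to have mass one. Thus $I-\mu$ approximates $-\Delta$. Let $\nu=\mu_{k+1}$. In the units of level $k$ its density is proportional to $M^{-2}\varphi(x/M)$.

\begin{lemma}\label{LmG}
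There is a smooth radial function $g$ supported in $B(0,5M)$ such that $G=I+g$ satisfies
\begin{equation}\label{GId}
G(I-\mu)=I-\nu+\fe,\qquad |\fe|\le\eta^{50},\qquad \textstyle\int G=M^2+O(\eta^{50}).
\end{equation}
On its support $|g(x)|\le C\ln\frac{20M}{1+|x|}$. Moreover $|\nabla^jg(x)|\le C(1+|x|)^{-j}$ for $j=1,2$, and
$\nabla g(x)=-\frac{x}{2\pi|x|^2}+O(|x|^{-2}+M^{-1})$ for $|x|\ge1$.
\end{lemma}
In particular $\int(|g|^q+|\nabla g|^q)\le C_qM^2$ for $q\ge1$, and
\begin{equation}\label{GLog}
g(0)=\frac{\ln M}{2\pi}+O(1),\qquad
\int\partial_ig\,\partial_jg=\delta_{ij}\frac{\ln M}{4\pi}+O(1).
\end{equation}

\begin{lemma}\label{LmRos}
Let $\Psi(x)$ be centered random variables such that $\Psi(x)$ depends only on the environment in $B(x,400)$. Put $\Psi_q=\sup_x\|\Psi(x)\|_q$. Then for $q\ge2$ and deterministic $f$
\begin{equation}\label{Ros}
\Big\|\int f\Psi\Big\|_q\le C_q\Big(\big(\textstyle\int f^2\big)^{1/2}\Psi_2+\big(\textstyle\int|f|^q\big)^{1/q}\Psi_q\Big),
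\end{equation}
and for $q>2$
\begin{equation}\label{RosSup}
\Big\|\max_{|x|\le M}|(g\Psi)(x)|\Big\|_q\le C_qM^{2/q}\big(M\Psi_2+M^{2/q}\Psi_q\big).
\end{equation}
\end{lemma}

\section{The results.}\label{ScResults}
For each $\breps>0$ there is an $\eps>0$ such that the following two theorems hold under \eqref{Iso} and \eqref{Small}.

\begin{theorem}\label{ThCLT}{\bf (Functional CLT)}
There is a constant $D>0$ such that, for $\rP$-almost every $\omega$, the process $\xi(\lfloor nt\rfloor)/\sqrt n$ converges in law under $\mathbb P_{\omega,0}$ to the planar Brownian Motion with covariance $DtI$.
\end{theorem}

\begin{theorem}\label{ThRec}{\bf (Recurrence)}
For $\rP$-almost every $\omega$ the walk is recurrent.
\end{theorem}

\begin{example}
The theorems apply if $|\omega(0,v)-\frac14|$ is uniformly small, which is the setting of \cite{BK}. They also apply to rare strong defects. For instance, let each site, with a small probability, choose a direction uniformly at random and give it weight $1-3\breps$, the remaining sites being symmetric.
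\end{example}

\begin{remark}
Recurrence is not deduced from the CLT. The usual deduction requires a finite invariant measure for the environment viewed by the particle, and we do not construct one. Heuristically, the role of the bounded invariant density of \cite{DG} is played at scale $L$ by $\exp(\mathcal W(2\ln\ln L))/\ln L$, where $\mathcal W$ is a Brownian Motion. The Green function is the integral of this expression against $d\ln L$. Any faster power of $\ln L$ would make it finite, which is why the exact constant $1/(4\pi)$ in \eqref{Scales} matters. We prove the lower bound suggested by this picture. We make no claim about strong disorder.
\end{remark}

\section{Renormalization of the generator.}\label{ScRG}
\subsection{General result.}
\begin{proposition}\label{PrRG}
At each level there are local kernels $U$ and $e$ such that
\begin{equation}\label{Rep}
U(I-\fP)=I-\mu-e.
\end{equation}
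Moreover $e=\bar e+a+r$, where $\bar e=\rE e$, the kernels $a,r$ are local and centered, and $a\one=r\one=0$. Define $b$ and $\Sigma\ge0$ by
\[
b(x)=\int(y-x)a(x,y)\,dy,\qquad \int\rE\big(b_i(0)b_j(x)\big)dx=\Sigma\,\delta_{ij}.
\]
Then:
\begin{enumerate}
\item[(H1)] $|e|\le3$ and $\|\max_{|x|\le1}|e|(x)\|_p\le\eta M$;
\item[(H2)] $|\bar e|\le\eta^2M^{-1/2}$, the moments of $\bar e$ of order at most two vanish, and $\|\max_{|x|\le1}|r|(x)\|_{100}\le\eta^{20}$;
\item[(H3)] $|a(x,y)|\le M^C$, $\ \|\max_{|x|\le1,\,y}|a(x,y)|\|_{100}\le\eta^{0.98}$ and $\|a(x,y)\|_4\le A\eta$;
\item[(H4)] $|\rE\prod_{i=1}^3a(x_i,y_i)|\le A^5\eta^4$ for all $x_i,y_i$, and $|\rE(aGa)|\le\eta^2M^{-3/4}$;
\item[(H5)] $\Sigma\le\eta^2$.
\end{enumerate}
\end{proposition}
The matrix defining $\Sigma$ is scalar because it is symmetric and rotation invariant. Note that \eqref{Rep} gives $e\one=0$. It also gives $h(x)=\mu h(x)+eh(x)$ whenever $h$ is $\fP$-harmonic in $B(x,R)$. The rest of this section proves the proposition by induction on the level.

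\subsection{The construction.}
Given local kernels with $\tilde U(I-\fP)=I-\mu-\tilde e$, $|\tilde e|\le2$ and $|\rE\tilde e|$ small, we \emph{normalize} them by setting
\[
z=1+\frac{\int|y|^2\,\rE\tilde e(0,y)dy}{\int|y|^2\mu(y)dy},\qquad
U=\frac{\tilde U}z,\qquad e=\frac{\tilde e}z+\Big(1-\frac1z\Big)(I-\mu).
\]
Then \eqref{Rep} holds, the moments of $\rE e$ of order at most two vanish, and
$|z-1|+|e-\tilde e|\le C|\rE\tilde e|$.

\emph{Level $0$.} Let $\fP_0$ be the kernel of the simple random walk and $\mathcal A$ its potential kernel. Thus $(\fP_0-I)\mathcal A=\one_{\{0\}}$ and $\mathcal A(x)=\frac2\pi\ln|x|+\mathrm{const}+O(|x|^{-2})$ on $\Z^2$ \cite[Section 4.4]{LL}. The function $V=\mu\mathcal A-\mathcal A$, used as a convolution matrix, satisfies $V(I-\fP_0)=I-\mu$. Since $\varphi$ is radial, $V=O(L_0^{-2})$ at distances between $5L_0$ and $8L_0$. Let $u_0$ be $V$ multiplied by a smooth radial cutoff which passes from $1$ to $0$ between $6L_0$ and $7L_0$. Then $|u_0(I-\fP_0)-(I-\mu)|\le C/L_0$. The asymptotics of $\mathcal A$ also give
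\begin{equation}\label{U0}
\sum u_0=(4+o(1))L_0^2,\qquad \sum|u_0|\le CL_0^2,\qquad \max|u_0|\le C\ln L_0 .
\end{equation}
Let the row $x$ of the matrix $\tilde U$ be $u_0(\cdot-x)$ if $|\omega(y,v)-\frac14|\le L_0^{-3}$ for all $y\in B(x,R)$ and all $v$. Otherwise let it be zero. Then $|\tilde e|\le C/L_0$ in the first case and $|\tilde e|\le2$ in the second. The probability of the second case tends to zero with $\eps$. After normalization, (H1)--(H5) hold with $a=0$.

\emph{The inductive step.} We use the units of level $k$. Call $x$ \emph{regular} if $|e|\le\eta^{1/3}$ on $B(x,140M)$. Let $Q=\sum_{j=0}^{20}(Ge)^j$. By \eqref{GId},
\[
QG(I-\mu-e)=Q(I-Ge)-Q\nu+Q\fe=I-(Ge)^{21}-Q\nu+Q\fe.
\]
For a regular $x$ we take the rows $x$ of
\begin{equation}\label{Reg}
\tilde U=QGU,\qquad \tilde e=(Q-I)\nu+(Ge)^{21}-Q\fe.
\end{equation}
For an irregular $x$ let $\mathcal G$ and $\mathcal H$ be the Green kernel and the exit kernel of the walk in $B(x,140M)$. We take the rows $x$ of
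\begin{equation}\label{Irreg}
\tilde U=(I-\nu)\mathcal G,\qquad \tilde e=(I-\nu)\mathcal H.
\end{equation}
In both cases $\tilde U(I-\fP)=I-\nu-\tilde e$ and $|\tilde e|\le2$, and both kernels are local at level $k+1$. Normalizing them, with a factor $z=z_k$, we get $U'$ and $e'$. Finally we put
\[
a'=z^{-1}\big((Q-I)\nu-\rE(Q-I)\nu\big),\qquad r'=e'-\bar e'-a'.
\]

\subsection{The mean and the remainder.}
Let $Y_1$ be the maximum of $|e|$ on $B(0,RM)$, attained at $x_*$. Let $Y_2$ be its maximum on $B(0,RM)\setminus B(x_*,3R)$. Cover $B(0,RM)$ by $CM^2$ unit discs. By (H1) and the independence of distant discs,
\begin{equation}\label{Y12}
\|Y_1\|_p\le CM^{1+2/p}\eta,\qquad \|Y_1Y_2\|_p\le M^C\eta^2,\qquad \rP(Y_1>\eta^{1/3})\le\eta^{0.6p}.
\end{equation}
Hence $\max_{|x|\le M}|\tilde e-(Q-I)\nu|(x)=O^*(\eta^{21})$. Also, the density of $(Ge)^j\nu$ is at most $M^CY_1^j$ and at most $M^C$. Substituting $e=\bar e+a+r$ and using (H2), we obtain
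\[
\rE\tilde e=G\bar e\nu+G\,\rE(aGa)\,\nu+O^*(\eta^3).
\]
If $K$ is a convolution kernel of bounded range whose moments of order less than $j$ vanish, then $|K\nu|\le CM^{-j}|K|$. This applies to $\bar e$ with $j=3$. It applies to $\rE(aGa)$ with $j=2$, because this kernel is even, has zero mass and has range at most $3R$. As $|G|\le CM^2$, (H2) and (H4) give
\begin{equation}\label{Zk}
|\rE\tilde e|+|z-1|\le C\eta^2M^{-3/4}.
\end{equation}
This proves (H2) and the first two bounds of (H3) at level $k+1$. It also shows that $\prod z_k$ converges to a number close to $1$.

\subsection{Large fields.}
\begin{lemma}\label{LmDefect}
If $|x|\le M$ and $x$ is irregular then
$|\tilde e|(x)\le CY_1M^{-1}\ln M+M^CY_2+\eta^{50}$.
\end{lemma}
\begin{proof}
By \eqref{Irreg} we must bound $|h(x)-\nu h(x)|$ for functions $|h|\le1$ which are harmonic in $B(x,140M)$. Let $f$ be the restriction of $eh$ to $B(x_*,3R)$. By \eqref{Rep} and \eqref{GId},
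\begin{equation}\label{hRep}
|h-\nu h-Gf|\le CM^2Y_2+\eta^{50}\qquad\text{on }B(x,10M).
\end{equation}
If $|x_*-x|>6M$ then $Gf(x)=0$ and we are done. Otherwise put $\Omega=\osc_{B(x_*,4R)}h$, so that $|f|\le Y_1\Omega\le3\Omega$. Let $s\ge8R$ be a constant. On the lattice boundary of $B(x_*,s)$ we have
\[
Gf(y)=g(y-x_*)\int f+O(\Omega/s).
\]
Since $g$ is radial, the oscillation of $Gf$ on that boundary is $O(\Omega/s)$. The oscillation of $\nu h$ there is $O(s/M)$. By \eqref{hRep} and the maximum principle,
\[
\Omega\le C\Omega/s+Cs/M+CM^2Y_2.
\]
Taking $s$ large we get $\Omega\le C(M^{-1}+M^2Y_2)$. It remains to use $|Gf|\le CY_1\Omega\ln M$ in \eqref{hRep}.
\end{proof}

If some $|x|\le M$ is irregular then $Y_2\le\eta^{-1/3}Y_1Y_2$. So by \eqref{Y12} the irregular rows contribute at most $C\eta M^{2/p}\ln M+M^C\eta^{5/3}$ to the norm in (H1).

For a regular row, \eqref{Reg} gives $|\tilde e-Ge\nu|\le M^C\eta^{1/3}Y_1+\eta^{49}$. Write
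\[
Ge\nu=G\bar e\nu+(e-\bar e)\nu+g(e-\bar e)\nu .
\]
The first term is $O(\eta^2)$. The second is at most $C(Y_1+\eta^2)/M$, since the rows of $e-\bar e$ sum to zero. For the third, fix $y$ and apply \eqref{RosSup} to $\Psi(w)=((e-\bar e)\nu)(w,y)$. By (H1)--(H3), $\Psi_2\le CA\eta M^{-3}$ and $\Psi_p\le C\eta M^{-2}$. Integrating over $|y|\le11M$ gives the bound $CA\eta M^{4/p}$. Altogether
$\|\max_{|x|\le M}|e'|(x)\|_p\le CA\eta M^{4/p}\le\eta'M'$, and (H1) is proved.

\subsection{Moments of the small field.}
By a \emph{form of size $c$ at $w$} we mean an expression $\int a(w,w')f(w')dw'+c'a(w,v)$ with deterministic $|f|,|c'|\le c$. By (H3) and (H4), moments of order two, three and four of such forms are bounded by the product of the sizes times $CA^2\eta^2$, $CA^5\eta^4$ and $CA^4\eta^4$ respectively. Their joint cumulants vanish unless the base points are within $6R$ of each other. Put $\Phi=aG$. Since $a\one=0$, Taylor's formula shows that:
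\begin{itemize}
\item $(a\nu)(w,y)$ has size $CM^{-3}$, and $(a\nu)(w,y)-b(w)\cdot\nabla\nu(w-y)$ has size $CM^{-4}$;
\item $\Phi(w,v)$ has size $C(1+|w-v|)^{-1}$ and vanishes for $|w-v|>6M$;
\item $\Phi(w,v)-b(w)\cdot\nabla g(w-v)$ has size $C(1+|w-v|)^{-2}$.
\end{itemize}
The density of $za'$ at level $k+1$ is $a_1+a_2+O^*(\eta^3)$, where
\[
a_1=M^2Ga\nu,\qquad a_2=M^2\big(G\Phi a\nu-\rE(G\Phi a\nu)\big)=O^*(\eta^2).
\]

\emph{Fourth moment.} Put $f(w)=M^2g(x-w)\nabla\nu(w-y)$. By \eqref{Ros},
$\|a_1(x,y)-\int f\cdot b\|_4\le CA\eta/M$. We have $\int|f|^2\le C$, $\int|f|^4\le CM^{-2}$ and $\int|\nabla f|^2\le CM^{-2}\ln M$. Therefore
\[
\Var\int f\cdot b=\Sigma\int|f|^2+O(A^2\eta^2M^{-1/2}),
\]
and the fourth cumulant of $\int f\cdot b$ is $O(A^4\eta^4M^{-2})$. By (H5), $\|a'(x,y)\|_4\le C\eta$ with $C$ independent of $A$. This completes (H3) if $A$ is large.

\emph{Third moment.} Let $\bar G(w)=\ln\frac{20M}{1+|w|}$ for $|w|\le10M$, and $\bar G(w)=0$ otherwise. The mass of $|G|$ in $B(w,10R)$ is at most $C\bar G(w)$, and $\int\bar G^3\le CM^2$. Hence a product of three factors $a_1$ has expectation at most
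$CA^5\eta^4M^{-3}\int\bar G^3\le CA^5\eta^4/M$.

The expectation of $a_1(x_1,y_1)a_1(x_2,y_2)a_2(x_3,y_3)$ involves four forms. Expand it into three pairings and a fourth cumulant. The cumulant contributes $O(A^4\eta^4/M)$. The pairing of the two factors $a_1$ cancels because $a_2$ is centered. Each of the other two pairings is bounded, up to exchanging $x_1$ and $x_2$, by
\[
\frac{CA^4\eta^4}{M^3}\iint_{|w-v|\le7M}\frac{\bar G(x_1-w)\bar G(x_3-w)\bar G(x_2-v)}{1+|w-v|}\,dv\,dw\le CA^4\eta^4 .
\]
Here the integral in $v$ is $O(M)$ and the integral in $w$ is $O(M^2)$. All remaining terms are $O^*(\eta^5)$. So the third moments of $a'$ are at most $CA^4\eta^4\le A^5\eta'^4$.

\emph{The kernel $\rE(a'G'a')$.} It equals $z^{-2}G\,\rE(aFa)\,\nu+O^*(\eta^3)$, where $F=\nu G'G$. In the units of level $k$ we have $|\nabla(\nu G')|\le CM^{-3}$, so $|\nabla F|\le C/M$. The kernel $\rE(aFa)$ involves only the values of $F$ in $B(0,3R)$, and it does not change if a constant is subtracted from $F$. Hence $|\rE(aFa)|\le CA^2\eta^2/M$. This kernel is even and has zero mass and bounded range. Therefore $|G\,\rE(aFa)\,\nu|\le CA^2\eta^2/M$, which completes (H4).

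\subsection{The strength of the disorder.}
\begin{lemma}\label{LmFlow}
$\displaystyle\Sigma'=\Sigma-\frac{\ln M}{4\pi}\,\Sigma^2+O(A^5\eta^4)$.
\end{lemma}
\begin{proof}
For stationary finitely dependent fields put $\langle X,Y\rangle=\int\operatorname{Cov}(X(0),Y(x))dx$. For a convolution kernel $K$ we have $\langle KX,Y\rangle=(\int K)\langle X,Y\rangle$. Apply $a'$ to the first coordinate function, which is preserved by $\nu$ and annihilated by $\bar e$. Up to an additive constant, the result in the units of level $k$ is
\[
z^{-1}G\big(b_1+\Phi b_1+\Phi^2b_1+\bar eGb_1\big)+O^*(\eta^4).
\]
The last term in the bracket does not contribute to $\langle\cdot,\cdot\rangle$ because $\int\bar eG=0$. The change of units produces a factor $M^{-4}$, which cancels $(\int G)^2$. Using \eqref{Zk} we get
\begin{equation}\label{SigmaExp}
\Sigma'=\Sigma+2\langle b_1,\Phi b_1\rangle+\langle\Phi b_1,\Phi b_1\rangle+2\langle b_1,\Phi^2b_1\rangle+O(\eta^4).
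\end{equation}
The term $\langle b_1,\Phi b_1\rangle$ is an integral of third moments over a bounded region, so it is $O(A^5\eta^4)$. In the next two terms the fourth cumulants are likewise integrated over a bounded region and give $O(A^4\eta^4)$. It remains to compute the pairings.

In a pairing the two pairs sit at a separation $v$. We replace each $\Phi$ by $b\cdot\nabla g$ and evaluate $\nabla g$ at $\pm v$. The error is $O(A^4\eta^4(1+|v|)^{-3})$, which is integrable. Each pair then integrates to $\Sigma\delta_{ij}$. Now
\[
\langle\Phi b_1,\Phi b_1\rangle=\iiint\operatorname{Cov}\big(\Phi(0,v)b_1(v),\,\Phi(x,w)b_1(w)\big)\,dx\,dv\,dw .
\]
The pairing $(0,x)(v,w)$ gives $\Sigma^2\int|\nabla g|^2$. The pairing $(0,w)(v,x)$ gives
$\Sigma^2\int\partial_1g(-v)\partial_1g(v)dv=-\Sigma^2\int(\partial_1g)^2$. Next,
\[
\langle b_1,\Phi^2b_1\rangle=\iiint\rE\big(b_1(x)\Phi(0,v)\Phi(v,w)b_1(w)\big)\,dx\,dv\,dw .
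\]
The pairing $(x,v)(0,w)$ gives $-\Sigma^2\int(\partial_1g)^2$. The pairing $(x,0)(v,w)$ vanishes exactly, since $\int\rE(\Phi(v,w)b_1(w))dw$ does not depend on $v$ and $\int\Phi(0,v)dv=0$. The pairing $(x,w)(0,v)$ vanishes since $\int\Phi(v,w)dw=0$. By \eqref{GLog}, the total in \eqref{SigmaExp} is
$\Sigma^2(2-1-2)\ln M/(4\pi)+O(A^5\eta^4)$.
\end{proof}

The function $\Sigma-\Sigma^2\ln M/(4\pi)$ increases on $[0,\eta^2]$. If $A_*\ge CA^5$ then
\[
\Sigma'\le\eta^2-\eta^4\Big(\frac{\ln M}{4\pi}-A_*\Big)\le\eta'^2 .
\]
This is (H5), and Proposition \ref{PrRG} is proved.

\section{Exit probabilities.}\label{ScExit}
Relation \eqref{Rep} gives no information near the boundary of a domain. We therefore need a separate estimate showing that the walk can move in every direction. For $s\ge1$, measured in the original units, call a site $x$ \emph{$s$-open} if the walk started at $x$ hits each disc $B(x',s)$ with $|x'-x|\le10s$, before leaving $B(x,100s)$, with probability at least $c_0$. We fix $c_0\le4^{-10^4}$ so small that the simple random walk has this property for all $s\ge1$ with $2c_0$ in place of $c_0$.

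\subsection{The Dirichlet problem.}
At level $k$ put
\[
\ft=L^{-2}U\one,\qquad\theta=\rE\ft(0),\qquad
T(x)=L^{-2}\max_y\mathbb E_{\omega,y}\big(\text{exit time from }B(x,400)\big).
\]
Maxima and sums of $T$ are taken over a fixed maximal $1$-separated set of sites, called the \emph{net}.

\begin{lemma}\label{LmDir}
Let $\mathcal D$ be a disc or an annulus and $\vartheta\in\{0,1\}$. Let $F$ be smooth near the closure of $\mathcal D$, with $-\Delta F=\vartheta\theta$. Let $C\le s\le1/\eta$, let $\tau$ be the exit time from $s\mathcal D$, and put
\[
u(x)=\mathbb E_{\omega,x}\big(F(\xi(\tau)/s)+\vartheta\tau/(sL)^2\big).
\]
Suppose that in the $s$-neighborhood of $s\mathcal D$ all sites are $L$-open and $s^2|e|\le c$. Then, with maxima over that neighborhood,
\[
\max_{s\mathcal D}|u-F(\cdot/s)|\le C\Big(s^{-1}+s^2\max|e|+\vartheta\max|\ft-\theta|+\vartheta s^{-2}\max T\Big).
\]
The constants depend only on $\mathcal D$ and the $C^3$ norm of $F$.
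\end{lemma}
\begin{proof}
Let $w=u-F(\cdot/s)$, and let $W$ be the maximum of $|w|$ on $s\mathcal D$. Note that $w=0$ at the exit points. Call $x$ interior if $B(x,R)\subset s\mathcal D$. At an interior point, \eqref{Rep} gives $(I-\mu-e)u=\vartheta\ft/s^2$. Also $(I-\mu)F(\cdot/s)=\vartheta\theta/s^2+O(s^{-3})$. Hence
\[
|(I-\mu)w|\le(W+C)\max|e|+\vartheta s^{-2}\max|\ft-\theta|+Cs^{-3}.
\]
By the maximum principle for $\mu$ with a quadratic barrier, $W$ exceeds the maximum of $|w|$ over non-interior points by at most $Cs^2$ times this bound.

From a non-interior point $x$, twenty uses of openness along the normal take the walk out of $s\mathcal D$ before it leaves $B(x,399)$. Stopping at the first of these two exits gives
\[
|w(x)|\le(1-c_0^{20})W+C/s+\vartheta s^{-2}\max T .
\]
We combine the two bounds and move the terms containing $W$ to the left.
\end{proof}

\begin{lemma}\label{LmOpen}
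Let $L_k\le s\le L_{k+1}$, or let $k=0$ and $1\le s\le L_1$. The probability that some site within distance $s$ of the origin is not $s$-open is at most $\eta_k^{p/2}$.
\end{lemma}
\begin{proof}
For $k=0$ this holds if $\eps$ is small. Suppose that it holds for $k$, and work at level $k$. Call a site \emph{fine} if it is $L$-open and $|e|\le\eta^{1/3}$ there. A unit disc contains a site which is not fine with probability at most $2\eta^{p/2}$, and distant discs are independent. Let $M\le s\le M^3$. Outside an event of probability $M^C\eta^p\le\eta'^{p/2}$, all sites of $B(0,200s)$ which are not fine lie within $3R$ of a single point $x_*$.

Put $\delta=s/1000$. Apply Lemma \ref{LmDir} with a logarithmic $F$ to an annulus with center $y$ and radii $\delta$ and $8\delta$. If $|y-x_*|\ge s/20$, it shows that the walk started in $B(y,4\delta)$ hits $B(y,\delta)$ before leaving $B(y,8\delta)$ with probability at least $1/4$.

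Now start the walk at $x\in B(0,s)$ and run it until it is outside $B(x_*,s/10)$. From there a chain of at most $10^4$ such moves, going around $x_*$ if necessary, leads into any prescribed disc $B(x',s)$ with $|x'-x|\le10s$. The chain stays in $B(x,100s)$. So $x$ is $sL$-open.
\end{proof}

\subsection{Traps.}
In this subsection we use the original units. Let $h(y)$ be the probability that the walk started at $y$ leaves $B(0,256l)$ before hitting $B(0,l)$. Put $\fp(l)=\min_{|y|\ge16l}h(y)$.

\begin{lemma}\label{LmTrap}
$\|1/\fp(l)\|_{400}\le4$ for all $l\ge L_0$.
\end{lemma}
\begin{proof}
Below $\delta$ denotes quantities which can be made arbitrarily small by the choice of $\eta_0$ and $\eps$. The Brownian analogue of $\fp(l)$ is $1/2$. Hence $\rP(\fp(l)<1/3)\le\delta$. For $l\le L_1$ this follows by comparison with the simple random walk, and for $L_{k+1}\le l\le L_{k+2}$ from Lemmas \ref{LmDir} and \ref{LmOpen} at level $k$. By ellipticity, $\fp(l)\ge\breps^{\,Cl}$. So it suffices to prove that
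\begin{equation}\label{TrapTail}
\rP\big(\fp(l)<\exp(-Cn)\big)\le\delta^n\qquad\text{for }200\le n\le l.
\end{equation}

Let $s=l/n$. For $j\in\Z^2$ let $h_j$ be the minimum of $h$ on $B(sj,s)$. Call $j$ good if all sites of $B(sj,3s)$ are $s$-open. By Lemma \ref{LmOpen}, these events have probability close to one, and their range of dependence is bounded. A union bound shows that, outside an event of probability $\delta^n$, every self-avoiding path of $n$ sites in $\{|j|\le300n\}$ contains at least $n/2$ good sites. Assume that this is the case.

Let $t=c_0^i\ge\fp(l)$, where $i\ge1$. The function $h$ is superharmonic outside $B(0,l)$. So there is a path from $\{|y|\ge16l\}$ to $B(0,l)$ on which $h\le t$. Hence the finite set $\{j:h_j\le t\}$ has a $*$-connected component of diameter at least $14n$ which reaches $\{|j|\ge15n\}$. The exterior $*$-boundary of a finite $*$-connected subset of $\Z^2$ is connected \cite{Ti}. This boundary therefore contains a self-avoiding path of $n$ sites in $\{13n\le|j|\le300n\}$.

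Each site $j$ of that path has $h_j>t$ and has a $*$-neighbor $j'$ with $h_{j'}\le t$. If $j$ is good, then openness and superharmonicity give $h_{j'}\ge c_0h_j$. Thus at least $n/2$ sites with $|j|\le300n$ satisfy $t<h_j\le t/c_0$. These sets of sites are disjoint for different $i$. So there are at most $Cn$ admissible values of $i$, which proves \eqref{TrapTail}.
\end{proof}

\section{The Central Limit Theorem.}\label{ScCLT}
\subsection{Expectation of the exit time.}
\begin{lemma}\label{LmTime}
There is a constant $C_T$ such that at every level
\[
\|T(0)\|_8\le C_T,\qquad \Big\|\max_{|x|\le1}|\ft(x)-\theta|\Big\|_4\le\eta^{10}.
\]
Moreover $\theta_k\in[3,5]$ and $\theta_k$ converges to a limit $\theta_\infty$.
\end{lemma}
\begin{proof}
At level $0$ this follows from \eqref{U0} if $\eps$ is small. By ellipticity and bounded convergence we may also assume that $\|T_0(0)\|_{200}\le C$. Suppose that the bounds hold up to level $k$, and write $M=M_k$, $T'=T_{k+1}(0)$.

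\emph{Large values of $T'$.} Let $j\le k$ and $N=L_{k+1}/L_j$, and use the units of level $j$. For $x$ in the net, consider the excursions which start on entering $B(x,25)$ and end on leaving $B(x,400)$. Each has mean duration at most $L_j^2T_j(x)$. After each of them the walk leaves $B(0,400N)$ without returning to $B(x,25)$ with probability at least $1/W_x$. Here $W_x$ is the product of the variables $1/\fp(16^i\cdot25L_j)$, centered at $x$, over $0\le i\le\log_{16}N+C$.

The factors with even $i$ are independent, and so are those with odd $i$. By Lemma \ref{LmTrap} and the Schwarz inequality, $\|W_x\|_{200}\le CN^{1/2}$. Let $\bar T_j$ be the average of $T_j$ over the $\asymp N^2$ net points in $B(0,401N)$. Then
\[
T'\le C\,\bar T_j\max_xW_x .
\]
We have $\rP(\max W_x>N^{0.6})\le CN^{-18}$. By Rosenthal's inequality, $\|\bar T_j-\rE\bar T_j\|_8\le CC_T/N$. Hence $\rP(\bar T_j>N^{0.4})\le N^{-11}$ and $\rP(T'>CN)\le2N^{-11}$.

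For $M^{10}\le t\le L_{k+1}/L_0$ choose $j$ such that $t/M\le N\le t$. For $t>L_{k+1}/L_0$ take $j=0$, which gives $\|T'\|_{100}\le CN^{0.51}$. In both cases $\rP(T'>Ct)\le Ct^{-9}$ for $t\ge M^{10}$. Consequently
\begin{equation}\label{TTail}
\rE\big(T'^8;\ T'>CM^{10}\big)\le1 .
\end{equation}

\emph{The bound on $T'$.} We return to level $k$. Let $\mathcal E$ be the event that in $B(0,401M)$ all sites are fine and $|\ft-\theta|\le1$. Then $\rP(\mathcal E^c)\le\eta^{30}$. On $\mathcal E$, Lemma \ref{LmDir} with $s=M$, $\vartheta=1$ and a quadratic $F$ gives $T'\le C+CM^{-2}\max T$, with $C$ independent of $C_T$. Together with \eqref{TTail} this yields
\[
\|T'\|_8\le C+CM^{-7/4}C_T+CM^{10}\eta^3+1\le C_T
\]
if $C_T$ is large.

\emph{The field $\ft'$.} Let $\hat\ft=\ft-\theta$ and $|x|\le M$. If $x$ is regular then $z\ft'=M^{-2}QG\ft$. Since $e\one=0$,
\[
z\ft'(x)=\theta+M^{-2}G\hat\ft(x)+O\big(M^C\eta^{1/3}\max|\hat\ft|+\eta^{50}\big).
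\]
By \eqref{RosSup} with $q=4$, $\|\max_{|x|\le M}M^{-2}|G\hat\ft(x)|\|_4\le CM^{-1/2}\eta^{10}$. If $x$ is irregular then $|z\ft'(x)|\le2T'$ by \eqref{Irreg}. By \eqref{Y12} and H\"older's inequality, this case contributes at most $\eta^{50}$ in $L^4$. Hence
\[
\Big\|\max_{|x|\le M}|z\ft'(x)-\theta|\Big\|_4\le CM^{-1/2}\eta^{10}.
\]
This gives the second bound at level $k+1$, and also $|z_k\theta_{k+1}-\theta_k|\le\eta_k^{10}$. The last claim follows from \eqref{Zk} and \eqref{U0}.
\end{proof}

\subsection{Proof of Theorem \ref{ThCLT}.}
At level $k$ consider the event that in $B(0,\eta^{-0.4})$ all sites are $L$-open and
\[
|e|\le\eta^{0.9},\qquad|\ft-\theta|\le\eta,\qquad T\le\eta^{-0.6}.
\]
By (H1) and Lemmas \ref{LmOpen} and \ref{LmTime}, it fails with probability $O(\eta^4)$. So for almost every $\omega$ it holds for all large $k$. Fix such an $\omega$.

Every large radius $l$ can be written as $sL_k$ with $\eta_k^{-1/3}\le s\le\eta_k^{-1/3}M_k^2$. For such $s$ the error in Lemma \ref{LmDir} tends to zero as $k\to\infty$. Apply the lemma to discs, with $F$ a harmonic polynomial and with $F(x)=\theta(1-|x|^2)/4$. For each $K$ we obtain the following as $l\to\infty$, uniformly in $|x|\le Kl$ (in the original units). If the walk starts at $x$ and $\tau$ is its exit time from $B(x,l)$, then $(\xi(\tau)-x)/l$ converges in law to the uniform distribution on the unit circle, and
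\[
\mathbb E_{\omega,x}\tau=(\theta_\infty/4+o(1))\,l^2 .
\]
Also $\max_y\mathbb E_{\omega,y}\tau\le Cl^2$. By the Markov property, $\mathbb E_{\omega,x}\tau^2\le Cl^4$.

Fix $\delta>0$ and a time horizon, and let $l=\delta\sqrt n$. Let $\tau_0=0$, and let $\tau_{j+1}$ be the first time after $\tau_j$ at which the walk leaves $B(\xi(\tau_j),l)$. As $n\to\infty$, the sequence $\xi(\tau_j)/\sqrt n$, $j\le C\delta^{-2}$, converges to a random walk with independent steps uniform on the circle of radius $\delta$. By Doob's inequality, the $L^2$ norm of
\[
\max_{j\le C\delta^{-2}}\big|\tau_j/n-j\delta^2\theta_\infty/4\big|
\]
is at most $C\delta+o(1)$. Between $\tau_j$ and $\tau_{j+1}$ the rescaled walk moves by at most $\delta+o(1)$. Letting $n\to\infty$ and then $\delta\to0$, we obtain the theorem from Donsker's theorem, with $D=2/\theta_\infty$. \qed

\section{The Green function and recurrence.}\label{ScGreen}
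We follow a point source at the origin through the renormalization. We first study a simplified recursion, in which the remainder $r$ and the large fields are discarded.

\subsection{An auxiliary recursion.}
At level $k$ let $E_k$ be the event that $|a(x,y)|\le\eta^{0.9}$ for all $|x|\le2RM$ and all $y$. By (H3), $\rP(E_k^c)\le\eta^7$. Put
\[
\cK=\one_{E_k}\sum_{j=1}^{20}\big((\bar e+a)G\big)^j,\qquad
\psi(y)=\int\cK(x,y)\,dx,\qquad \hat G=G\Big/\!\int G .
\]
We apply these kernels to functions $f$ supported in $B(0,2R)$. We identify $f$ with the signed measure $f\,dx$, so that its mass and its total variation $\|f\|$ do not depend on the level. The kernels $\cK$ and $\cK-\one_{E_k}\Phi$ are dominated on such $f$ by deterministic kernels with column sums at most $\eta^{0.8}$ and $\eta^{1.7}$ respectively. By Lemma \ref{LmG},
\begin{equation}\label{GContr}
\|\hat Gf\|\le C\Big|\int f\Big|+CM^{-1}\|f\|.
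\end{equation}

Let $f_0$ be $u_0$ normalized to have mass one, and define
\begin{equation}\label{Aux}
\zeta_k=\int\psi f_k,\qquad f_{k+1}=\frac{\hat G(I+\cK)f_k}{1+\zeta_k},\qquad
X_k=\ln(1+\zeta_k),\qquad\tilde\rho_k=\exp\sum_{j<k}X_j .
\end{equation}
Then $f_k$ has mass one and is supported in $B(0,R)$ at level $k$. By \eqref{GContr}, $\|f_k\|\le C$, and the map $f_k\mapsto f_{k+1}$ contracts distances between measures of mass one and bounded norm by the factor $M^{-1/2}$.

The leading part of $X_k$ is
\[
Z_k=\int_{10R\le|x|\le M/(10R)}b(x)\cdot\nabla g(x)\,dx .
\]
The $Z_k$ are centered. They are independent, because they depend on disjoint annuli. We have $\sum\rE|Z_k|^3\le C$, and by (H5) and \eqref{GLog}
\[
\Var Z_k\le\frac{\eta^2\ln M}{2\pi}+C\eta^2.
\]
By \eqref{Sums},
\begin{equation}\label{Vk}
V_k:=\sum_{j<k}\Var Z_j\le2\lambda_k+C\ln\lambda_k .
\end{equation}

\begin{lemma}\label{LmMean}
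$\|X_k-Z_k\|_2\le C\eta$ and $|\rE X_k+\frac12\Var Z_k|\le C\eta^2\sqrt{\ln M}$.
\end{lemma}
\begin{proof}
For $|y|\le R$ we have
\begin{equation}\label{Psi}
|\psi(y)|\le\eta^{0.8},\qquad\|\psi(y)-Z_k\|_2\le C\eta,\qquad|\rE\psi(y)|\le\eta^6 .
\end{equation}
For the second bound, replace $\psi(y)$ by $\int\Phi(x,y)dx$. The difference from $Z_k$ is an integral of forms whose size is $C(1+|x|)^{-2}$ in the annulus defining $Z_k$ and $C(1+|x|)^{-1}$ in the rest of $B(0,7M)$. So \eqref{Ros} applies. For the third bound, note that without the factor $\one_{E_k}$ the kernel $\cK$ is translation covariant and has zero row sums. Hence its column sums have mean zero, and they are bounded by $M^C$.

Let $\bar f_k$ be the deterministic solution of \eqref{Aux} with $\cK=0$. Put $d_k=\int\|f_k(y)-\bar f_k(y)\|_2dy$. We claim that
\begin{equation}\label{dk}
d_k\le C\eta\sqrt{\ln M}.
\end{equation}
Indeed,
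\[
f_{k+1}-\bar f_{k+1}=\hat G(f_k-\bar f_k)+\frac{\hat G\cK f_k-\zeta_k\hat Gf_k}{1+\zeta_k}.
\]
The first term contributes $Cd_k/M$ to $d_{k+1}$, since $f_k-\bar f_k$ has zero mass. In the second term we replace $f_k$ by $\bar f_k$ and $\cK$ by $\Phi$, at a cost $C\eta^{0.8}d_k+C\eta^{1.7}$. By \eqref{Psi}, $\|\zeta_k\|_2\le C\eta\sqrt{\ln M}+\eta^{0.8}d_k$. Finally, for $|y|\le R$, \eqref{Ros} and the Schwarz inequality give
\begin{align*}
M^{-2}\int\|(G\Phi)(w,y)\|_2\,dw
&\le\frac{C\eta}M+\frac{C\eta}M\Big(\iint_{|x|\le7M}\frac{g(w-x)^2}{(1+|x|)^2}\,dx\,dw\Big)^{1/2}\\
&\le C\eta\sqrt{\ln M}.
\end{align*}
So $d_{k+1}\le Cd_k/M+C\eta\sqrt{\ln M}$, which proves \eqref{dk}.

Since $f_k$ and $\bar f_k$ have mass one,
\begin{gather*}
\zeta_k-Z_k=\int(\psi-Z_k)\bar f_k+\int\psi\,(f_k-\bar f_k),\\
\rE\zeta_k=\int(\rE\psi)\bar f_k+\rE\int(\psi-Z_k)(f_k-\bar f_k).
\end{gather*}
By \eqref{Psi} and \eqref{dk}, $\|\zeta_k-Z_k\|_2\le C\eta$ and $|\rE\zeta_k|\le C\eta^2\sqrt{\ln M}$. It remains to use $X_k=\zeta_k-\zeta_k^2/2+O(\eta^{2.4})$.
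\end{proof}

\begin{lemma}\label{LmMix}
Let $\cR_j=X_j-\rE X_j-Z_j$. Then $\|\max_{i\le k}|\sum_{j<i}\cR_j|\|_2^2\le C\ln\lambda_k$.
\end{lemma}
\begin{proof}
Let $\cF_k$ be generated by the environment within distance $3RL_{k+1}$ of the origin, with $\cF_k$ trivial for $k<0$. Then $\cR_k$ is $\cF_k$-measurable and $Z_k$ is independent of $\cF_{k-1}$. Put $n=\lceil20/\kappa\rceil$. We claim that
\begin{equation}\label{Mixing}
\|\rE(X_k\,|\,\cF_{k-2n})-\rE X_k\|_2\le2\eta_k^3 .
\end{equation}
Let $k\ge2n$. For $y\in\Z^2$ with $|y|\le L_{k-n}$, let $X_k^y$ be the variable $X_k$ constructed with the origin moved to $y$. Outside an event of probability $C\eta_k^7$, the two recursions use the same kernels at levels $k-n,\dots,k$. The contraction property then gives $\|X_k-X_k^y\|_2\le\eta_k^3$.

There are at least $\eta_k^{-10}$ such points $y$ for which the translates of $\cF_{k-2n}$ by $-y$ are independent. The conditional expectations of $X_k-\rE X_k$ with respect to these translates are orthogonal projections onto mutually orthogonal subspaces. So one of them has norm at most $\eta_k^5$. By stationarity, $\|\rE(X_k^y\,|\,\cF_{k-2n})-\rE X_k\|_2\le\eta_k^5$ for this $y$. This proves \eqref{Mixing}.

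The variables $\cR_j-\rE(\cR_j\,|\,\cF_{j-2n})$ are martingale differences along each residue class modulo $2n$. Their norms are $O(\eta_j)$ by Lemma \ref{LmMean}. The result follows from Doob's inequality, \eqref{Mixing} and \eqref{Sums}.
\end{proof}

\begin{proposition}\label{PrRho}
{\rm(a)} With probability at least $1-C/\lambda_0$, $\ \eta_k^4\le\tilde\rho_k\le\eta_k^{-4}$ for all $k$.

{\rm(b)} $\rP(\sum_k\tilde\rho_k=\infty)\ge c$.
\end{proposition}
\begin{proof}
By Lemma \ref{LmMean} and \eqref{Sums},
\begin{equation}\label{LogRho}
\Big|\ln\tilde\rho_k+\frac{V_k}2-\sum_{j<k}Z_j-\sum_{j<k}\cR_j\Big|\le C\sqrt{\lambda_k}.
\end{equation}
Consider the indices $k$ with $2^i\lambda_0\le\lambda_k<2^{i+1}\lambda_0$. By \eqref{Vk}, Kolmogorov's inequality and Lemma \ref{LmMix}, the probability that $|\ln\tilde\rho_k|>2\lambda_k$ for one of them is at most $C/(2^i\lambda_0)$. This gives (a).

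Next we show that for all large $k$
\begin{equation}\label{Lower}
\rP\big(\ln\tilde\rho_k\ge-\lambda_k+\sqrt{\lambda_k}\big)\ge c .
\end{equation}
By Lemma \ref{LmMix}, $\sum_{j<k}\cR_j=o(\sqrt{\lambda_k})$ in probability. If $V_k\le\lambda_k$, then \eqref{Lower} follows from \eqref{LogRho} and Chebyshev's inequality. Suppose that $V_k>\lambda_k$. By the Berry--Esseen theorem, $\sum_{j<k}Z_j$ exceeds any given multiple of $\sqrt{\lambda_k}$ with probability bounded away from zero. Since $V_k/2\le\lambda_k+C\ln\lambda_k$, we again get \eqref{Lower}. The constant $c$ does not depend on $\eta_0$.

By \eqref{Lower}, with probability at least $c/2$ the inequality $\tilde\rho_k\ge\eta_k^2\exp\sqrt{\lambda_k}$ holds for at least $cn/2$ indices $k\in[n,2n]$. Recall that $\eta_k^{-2}\asymp k\ln k$. On this event $\sum_{k=n}^{2n}\tilde\rho_k$ is at least a constant times $\exp(\sqrt{\ln n})/\ln n$, which tends to infinity. This proves (b).
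\end{proof}

\subsection{Proof of Theorem \ref{ThRec}.}
Let $\mathcal E$ be the intersection of the following events:
\begin{itemize}
\item the event of Proposition \ref{PrRho}(a) and all the events $E_k$;
\item at every level, $|e|\le\eta^{1/3}$ and $|r|\le\eta^{19}$ on $B(0,2RM)$;
\item no row of $U_0$ with $|x|\le R$ was set to zero.
\end{itemize}
Its probability is close to one if $\eta_0$ and $\eps$ are small. By Proposition \ref{PrRho}(b), the event $\mathcal E\cap\{\sum\tilde\rho_k=\infty\}$ has positive probability. We show that the walk is recurrent on this event.

Let $\sigma_k=z_0\cdots z_{k-1}U_k\one_{\{0\}}$, and let $\rho_k=\int\sigma_k\,dx$ at level $k$. On $\mathcal E$ all the relevant rows are regular. So by \eqref{Reg}
\begin{equation}\label{SigmaRec}
\sigma_{k+1}=QG\sigma_k=G(I+\cK)\sigma_k+O\big(\eta^{18}\max|\sigma_k|\big)
\end{equation}
pointwise, and $\sigma_{k+1}$ is supported in $B(0,RM)$. We claim that for all $k$
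\begin{equation}\label{Compare}
\max|\sigma_k|\le\eta^{-7},\qquad\tilde\rho_k\le\rho_k\le10\tilde\rho_k,\qquad\|\sigma_k/\rho_k-f_k\|\le\eta^5 .
\end{equation}
For $k=0$ this follows from \eqref{U0}, with $\rho_0$ close to $4$. Suppose that it holds up to $k$. Then $\rho_k\ge\eta^4$. So \eqref{SigmaRec} shows that $\sigma_k/\rho_k$ obeys the recursion \eqref{Aux} with an error $O(\eta^7)$. The contraction property gives the third bound at level $k+1$. Also $\rho_{k+1}/\rho_k=(1+\zeta_k)(1+O(\eta^5))$, which gives the second.

For the first bound, expand $G\cK$ into products of $\bar e$, $a$ and $g$. The products containing $a$ or $g$ map $L^1$ to $L^\infty$ with norm at most $M^C\eta^{0.9}$. The others are powers of $\bar e$. Hence
\begin{equation}\label{Pointwise}
|\sigma_{k+1}-\sigma_k-g\sigma_k|\le\rho_k+2|\bar e|\max|\sigma_k|+\eta^{10}.
\end{equation}
We have $|g\sigma_k|\le C\rho_k\ln M\le C\eta^{-4}\ln M$, and $\sum_j|\bar e_j|\le1$ by (H2). Summing over the levels and using \eqref{Scales} gives
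$\max|\sigma_{k+1}|\le C\ln L_0+C\eta^{-6}$. This proves \eqref{Compare}.

Suppose now that the walk is transient. Then the Green function $h(x)=\sum_n\mathbb P_{\omega,x}(\xi(n)=0)$ is bounded by $h(0)$, and $(I-\fP)h=\one_{\{0\}}$. By \eqref{Rep}, $U_k\one_{\{0\}}=(I-\mu-e)h$. Hence $\max|\sigma_k|\le10h(0)$ for all $k$. On the other hand, \eqref{GLog} gives
\[
g\sigma_k(0)=\rho_k\Big(\frac{\ln M}{2\pi}+O(1)\Big)\ge2\rho_k .
\]
By \eqref{Pointwise},
\[
\sigma_{k+1}(0)\ge\sigma_k(0)+\rho_k-20|\bar e_k|\,h(0)-\eta_k^{10}.
\]
The last two terms are summable, while $\sum\rho_k=\infty$ by \eqref{Compare}. So $\sigma_k(0)\to\infty$, which is a contradiction.

Thus the walk is recurrent with positive $\rP$-probability. The chain is irreducible, so recurrence is a translation invariant property of $\omega$. By ergodicity it has probability one. \qed

\appendix
\section{Proofs of the preparatory lemmas.}
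\begin{proof}[Proof of Lemma \ref{LmG}]
We first work on $\mathbb R^2$, with $\nu(x)=M^{-2}\varphi(x/M)$. Let $N(x)=-\frac1{2\pi}\ln|x|$ and $\gamma=N-N*\varphi$. By Newton's theorem $\gamma$ is supported in $B(0,4)$. Its Fourier transform is $(1-\hat\varphi(q))/|q|^2$, so $\int\gamma=1$. Put $\Gamma(x)=\gamma(x/M)$, and define $w$ by
\[
\hat w(q)=\frac{|q|^2\hat\varphi(q)}{1-\hat\varphi(q)}.
\]
The function $\hat\varphi$ is radial, is less than $1$ away from the origin, and equals $1-|q|^2+O(|q|^4)$. Hence $w$ is a radial Schwartz function with $\int w=1$. The Fourier transform of $\delta_0-\nu+w*\Gamma$ is $(1-\hat\nu)/(1-\hat\varphi)$, so this measure satisfies \eqref{GId} with no error.

Let $w_M$ be $w$ smoothly and radially cut off between the radii $M/2$ and $M$. Put $g=w_M*\Gamma-\nu$. The cutoff causes errors smaller than any power of $M$. Passing to the lattice causes Riemann sum errors $O(M^C/L)$. Since $M=\eta^{-\kappa}$ and $L\ge\eta^{-100}$, this gives \eqref{GId}. The pointwise bounds follow from the rapid decay of $w$ and the formula
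$\Gamma(x)=N(x/M)-(N*\varphi)(x/M)$, in which $N*\varphi$ is smooth.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LmRos}]
Rosenthal's inequality \cite{Ro} states that for independent centered $\Psi_i$ and $q\ge2$
\[
\Big\|\sum\Psi_i\Big\|_q\le C_q\Big(\big(\sum\|\Psi_i\|_2^2\big)^{1/2}+\big(\sum\|\Psi_i\|_q^q\big)^{1/q}\Big).
\]
Split the integral into unit squares, and split the squares into a bounded number of classes, each consisting of independent terms. This gives \eqref{Ros}.

The function $g\Psi$ extends smoothly to $\mathbb R^2$. For $q>2$, the Sobolev inequality on unit discs bounds $\max_{|x|\le M}|g\Psi|^q$ by
$C\int_{|x|\le M+1}(|g\Psi|^q+|\nabla g\,\Psi|^q)$. Taking expectations and applying \eqref{Ros} to $g$ and $\nabla g$ gives \eqref{RosSup}.
\end{proof}

\end{document}
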